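\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{enumerate}

\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\bM}{{\mathbb{M}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{Coarse and uniform embeddings of the Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification:} 46B85; 46L52; 46B09.}
\thanks{{\it Key words:} Schatten classes, coarse embeddings, Mazur maps, Gaussian chaos}

\begin{abstract}
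Let $Y$ be a Banach space with nontrivial type and $1\leq p<\infty$. We
show that if the Schatten class $S_p$ embeds coarsely or uniformly into
$Y$, then it is finitely representable in $Y$. Thus the trace class has
no such embedding into a uniformly convex space and, in contrast with
the commutative case, $S_p$ has one into some noncommutative
$L_q$-space, $1<q<\infty$, only if it is linearly isometric to a subspace
of such a space.
\end{abstract}

\maketitle

\section{Introduction}

Given a von Neumann algebra $\M$, the Mazur maps
$M_{p,q}:u|x|\mapsto u|x|^{p/q}$ identify the unit balls of the spaces
$L_p(\M)$, $1\leq p<\infty$. Ricard \cite{Ric} proved that they are
$\min\{\frac pq,1\}$-H\"older there, so on balls the situation is the
same as for functions. We study what is left of this analogy on the
whole spaces. For a map $f$ between normed spaces, put
$$\rho(t)=\inf_{\|x-y\|\geq t}\|f(x)-f(y)\|,\qquad
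\omega(t)=\sup_{\|x-y\|\leq t}\|f(x)-f(y)\|.$$
It is a coarse embedding if $\omega$ is finite and $\rho(t)\to\infty$ as
$t\to\infty$. It is a uniform embedding if $\omega(t)\to0$ as $t\to0$
and $\rho(t)>0$ for $t>0$. Banach spaces and linear maps are real unless
otherwise stated, and our reference for noncommutative $L_p$-spaces is
\cite{PX}.

In the commutative case there is a global substitute for the Mazur map.
When $p\leq q$, some $f:L_p\to L_q$ satisfies
$\|f(x)-f(y)\|_q=\|x-y\|_p^{p/q}$ for all $x,y$ (Remark 5.10 in
\cite{MN1}, see \cite{MdS} for an equivariant version). Mendel and Naor
\cite{MN2} proved that $L_p$ embeds coarsely or uniformly into $L_q$
exactly when $p\leq\max\{q,2\}$. So the only obstruction is cotype, and
$L_1$ even embeds into a Hilbert space.

Much less is known for the Schatten classes. The cotype obstruction
applies to all targets with nontrivial type \cite{MN2}, and it has
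recently been extended to the target $S_1$ \cite{JLW}. For $p\neq2$,
$S_p$ does not embed into a Hilbert space, by the results of
\cite{AMM,Ran} on positive definite functions and the linear theory
\cite{P1} (see the discussion in \cite{NS}). Naor and Schechtman have
also announced metric forms of Pisier's property $(\alpha)$, which
obstruct Lipschitz and uniform embeddings of subsets of Schatten classes
into commutative $L_q$-spaces \cite{Sch}. As far as we know, it was not
decided whether $S_1$ embeds into some uniformly convex space, nor
whether $S_p$ embeds into $S_q$ when $p<q$ and $p,q\neq2$. We settle the
local embedding problem for every target with nontrivial type.

\medskip
\noindent\textbf{Theorem} \textit{Let $1\leq p<\infty$ and let $Y$ be a
Banach space with nontrivial type. If $S_p$ embeds coarsely or uniformly
into $Y$, then for all $n\geq1$ and $\eps>0$, $Y$ has a linear subspace
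$(1+\eps)$-isomorphic to $S_p^n$.}
\medskip

In other words $S_p$ is finitely representable in $Y$. Hence coarse,
uniform and linear isometric embeddability of $S_p$ into an ultrapower
of $Y$ are all equivalent. The assumption on $Y$ cannot be weakened to
finite cotype, since there is a space of finite cotype into which all
separable spaces embed coarsely and uniformly \cite{CL}.

\medskip
\noindent\textbf{Corollary} \textit{The following hold both for coarse
and for uniform embeddings.
\begin{enumerate}[i)]
\item If $1\leq p<2$, $S_p$ does not embed into any Banach space of type
$r>p$. In particular $S_1$ does not embed into any uniformly convex
space.
\item If $1\leq p<\infty$ and $1<q<\infty$, $S_p$ embeds into $L_q(\M)$
for some von Neumann algebra $\M$ if and only if $p=q$, $p=2$ or
$q<p<2$.
\end{enumerate}}
\medskip

We obtain two more results for $p\neq2$. The space $S_p$ embeds neither
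coarsely nor uniformly into a Banach lattice of finite cotype (Corollary
\ref{lattice}), which is a nonlinear form of a theorem of Pisier
\cite{P1}. Also, no map $f:S_p\to L_q(\M)$, $1<q<\infty$, satisfies
$\|f(x)-f(y)\|_q\approx\|x-y\|_p^\alpha$ with $0<\alpha<1$, even if
$q=p$ (Theorem \ref{snow}).

We start in section 2 with an arbitrary source space. We show that a
coarse Lipschitz map is at bounded distance from a map whose derivative
along a given Gaussian chaos is bounded on average, with constants free
of the dimension. For a chaos of order one, this is essentially the
smoothing by $K$-convexity of \cite{MN2,GMN}. The new point is the
passage to higher orders, for which we borrow the rotation used by
Fernique \cite{Fer} to estimate Gaussian tails. In section 3 we build a
copy of $S_p^n$ whose whole sphere is controlled by a single chaos of
order two, and we prove the Theorem. Section 4 combines the smoothing
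with the Mazur maps.

\section{General case}

In this section $Y$ has nontrivial type and $V$ is any finite
dimensional normed space. For a random vector $\zeta$, we write
$\|\zeta\|_{L_r}=(\bE\|\zeta\|^r)^{1/r}$.

By Pisier's theorem \cite{P2}, $Y$ is $K$-convex: the Rademacher and
Gaussian projections are bounded on $L_2(Y)$ (see also \cite{P3}). Thus
there is $K$ such that, for independent standard Gaussian variables
$g_i$ and $\Phi\in L_2(Y)$,
\begin{equation}\label{K1}
\Big\|\sum_i g_i\,\bE(g_i\Phi)\Big\|_{L_2}\leq K\|\Phi\|_{L_2},
\end{equation}
and the same holds for independent signs $\eps_i$. As $Y$ also has some
finite cotype $r$, we get
$(\sum_i\|\bE(\eps_i\Phi)\|^r)^{1/r}\leq K'\|\Phi\|_{L_2}$. By the
H\"older inequality we can fix an integer $m$, depending only on $Y$,
such that for all $\Phi:\{-1,1\}^m\to Y$
\begin{equation}\label{K2}
\frac1m\sum_{i=1}^m\big\|\bE(\eps_i\Phi)\big\|^2\leq\frac1{64}\,\bE\|\Phi\|^2.
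\end{equation}
Nothing else will be used about $Y$.

Let $\B$ be the Banach space of bounded uniformly continuous maps
$V\to Y$. Let $\cL$ be the space of $C^1$ maps $V\to Y$ whose
differential is bounded and uniformly continuous. For $x\in V$ and an
integrable random vector $\zeta$ in $V$, put
$$\tau_xF(y)=F(y+x),\qquad \partial_xF(y)=DF(y)x,\qquad
P_\zeta F(y)=\bE F(y+\zeta).$$
These operators commute. Both $\B$ and $\cL$ are stable under $\tau_x$
and $P_\zeta$, while $\partial_x$, $1-\tau_x$ and $1-P_\zeta$ send $\cL$
to $\B$.

As in \cite{AMM}, we average over $V$ with a translation invariant mean
$\mu$ on bounded uniformly continuous functions. For a square integrable
random element $G$ of $\B$, possibly constant, we set
$$[G]^2=\bE\,\mu\big(\|G(\cdot)\|^2\big)=\mu\big(\bE\|G(\cdot)\|^2\big).$$
The two expressions agree because $\mu$ commutes with Bochner integrals.
All the random elements below depend continuously on finitely many
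random vectors, so they are measurable. The seminorm $[\,\cdot\,]$ is
invariant under translations, even random ones. It decreases under
averages of translations and under conditional expectations.

\begin{lemma}\label{lazy}
For any integrable random vector $\zeta$ in $V$ and any $G\in\B$,
$$\Big[(1-\tau_\zeta)\Big(\frac{1+P_\zeta}2\Big)^{m-1}G\Big]\leq\frac14[G].$$
\end{lemma}

\begin{proof}
Fix $y,z_1,\dots,z_m\in V$ and apply \eqref{K2} to
$\Phi(\eps)=G\big(y+\sum_i\frac{1+\eps_i}2z_i\big)$. We have
$$\bE(\eps_i\Phi)=\frac12(\tau_{z_i}-1)\prod_{j\neq i}\frac{1+\tau_{z_j}}2\,G(y).$$
Taking the mean in $y$ gives
$$\frac1m\sum_{i=1}^m\Big[(1-\tau_{z_i})\prod_{j\neq i}
\frac{1+\tau_{z_j}}2\,G\Big]^2\leq\frac1{16}[G]^2.$$
Now let the $z_i$ be independent copies of $\zeta$, and in the $i$-th
term take the conditional expectation given $z_i$.
\end{proof}

Let $\gamma_d$ be the tensor product of $d$ independent standard
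Gaussian vectors of $\bR^N$. By a \emph{chaos of order $d$} in $V$ we
mean a random vector $\xi=\beta(\gamma_d)$, where $N$ is arbitrary and
$\beta:(\bR^N)^{\otimes d}\to V$ is linear. To smooth along $\xi$, we
define random tensors $\theta_d$ in $(\bR^N)^{\otimes d}$ by
$\theta_1=\gamma_1$ and
\begin{equation}\label{theta}
\theta_{d+1}=\sum_{j\geq1}t_j\sum_{i=1}^m\delta_{ij}\,\theta_d^{ij}\otimes h^{ij},
\qquad t_j=\frac{2^{-j}}m .
\end{equation}
Here all variables are independent, the $\theta_d^{ij}$ are copies of
$\theta_d$, the $h^{ij}$ are standard Gaussian vectors of $\bR^N$,
$\delta_{1j}=1$, and $\delta_{ij}$ is uniform on $\{0,1\}$ for $i\geq2$.
Since $\sum_jmt_j=1$, the series converges in $L_2$. Conditioning on
$h^{ij}$, we get by induction that for every $\beta$
\begin{equation}\label{size}
\|\beta(\theta_d)\|_{L_2}\leq\|\beta(\gamma_d)\|_{L_2}.
\end{equation}
The next proposition is our main estimate. We put $C_d=K(300m)^{d-1}$.

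\begin{prop}\label{smooth}
Let $\xi=\beta(\gamma_d)$ and $\eta=\beta(\theta_d)$. Assume that
$F\in\cL$ and $A,B\geq0$ satisfy
\begin{equation}\label{hyp}
[\tau_xF-F]\leq A+B\|x\|\qquad\text{for all }x\in V.
\end{equation}
Then
$$[\partial_\xi P_\eta F]\leq C_d\big(A+B\|\xi\|_{L_2}\big).$$
\end{prop}

\begin{proof}
If $d=1$, write $\xi=\sum_ig_ix_i$. Gaussian integration by parts gives
$$\partial_{x_i}P_\eta F(y)=\bE\big(g_i(F(y+\xi)-F(y))\big).$$
By \eqref{K1}, $[\partial_\xi P_\eta F]\leq K[\tau_\xi F-F]$, and we
conclude with \eqref{hyp}.

Assume the result for $d$. Let $\xi=\beta(\gamma_d\otimes h)$, where $h$
is a standard Gaussian vector independent of $\gamma_d$, and put
$a=A+B\|\xi\|_{L_2}$. For $u\in\bR^N$, let
$$\nabla_u=\partial_{\beta(\gamma_d\otimes u)},\qquad
H_j(u)=P_{t_j\beta(\theta_d\otimes u)}.$$
Note that $\nabla_u$ is linear in $u$. When a random vector is
substituted for $u$, $H_j(u)$ is a random operator: only $\theta_d$ is
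averaged. Apply the induction hypothesis to the map
$\beta(\,\cdot\otimes t_ju)$ for fixed $u$, then take the $L_2$-norm in
$u=h$. This shows that every $G\in\cL$ satisfying \eqref{hyp} also
satisfies
\begin{equation}\label{ind}
[\nabla_hH_j(h)G]\leq\frac{C_d\,a}{t_j}.
\end{equation}
Next put $\zeta_j=t_j\beta(\theta_d\otimes h)$ with $\theta_d$
independent of $h$, so that $P_{\zeta_j}=\bE H_j(h)$. Let
$$Q_j=\Big(\frac{1+P_{\zeta_j}}2\Big)^{m-1},\qquad
U_j(u)=\big(1-H_j(u)\big)Q_j.$$
Taking the conditional expectation given $h$ in Lemma \ref{lazy}, we get
\begin{equation}\label{quarter}
[U_j(h)G]\leq\frac14[G]
\end{equation}
for $G\in\B$, hence also for random $G$ independent of $h$. Finally, let
$P^{(j)}$ be the averaging operator associated with the image under
$\beta$ of the tail of \eqref{theta} starting at the index $j$. Then
$$P^{(1)}=P_\eta,\qquad P^{(j)}=P_{\zeta_j}Q_jP^{(j+1)}.$$

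Let $h',h_1,h_2,\dots$ be copies of $h$, independent of each other and
of $(\gamma_d,h)$. We claim that for every $j$ and every $F\in\cL$
satisfying \eqref{hyp},
\begin{equation}\label{step}
[\partial_\xi P^{(j)}F]\leq\frac{5C_d\,a}{t_j}
+\sqrt2\,\big[\partial_\xi P^{(j+1)}U_j(h_j)F\big].
\end{equation}
Indeed $G=Q_jP^{(j+1)}F$ satisfies \eqref{hyp}, and
$$[\partial_\xi P^{(j)}F]=[\nabla_hP_{\zeta_j}G]\leq[\nabla_hH_j(h')G].$$
The vectors $u=(h+h')/\sqrt2$ and $v=(h-h')/\sqrt2$ are again
independent standard Gaussian vectors, and
$$\nabla_h=\sqrt2\,\nabla_u-\nabla_{h'}=\sqrt2\,\nabla_v+\nabla_{h'}.$$
We split $G=H_j(u)G+(1-H_j(u))G$, and use the first expression of
$\nabla_h$ on the first part and the second one on the other. This gives
\begin{align*}
\nabla_hH_j(h')G={}&\sqrt2\,H_j(h')\,\nabla_uH_j(u)G
+\big(1-2H_j(u)\big)\,\nabla_{h'}H_j(h')G\\
&+\sqrt2\,H_j(h')\,\nabla_v\big(1-H_j(u)\big)G.
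\end{align*}
By \eqref{ind}, the first two terms contribute at most
$(\sqrt2+3)C_da/t_j$. The last one contributes at most
$\sqrt2\,[\nabla_vP^{(j+1)}U_j(u)F]$. As $(\gamma_d,v,u)$ has the same
law as $(\gamma_d,h,h_j)$, \eqref{step} follows.

To iterate, put $F_1=F$, $F_{j+1}=U_j(h_j)F_j$ and
$D_j=[\partial_\xi P^{(j)}F_j]$. For $j\geq2$, $F_j$ takes its values in
$\cL\cap\B$. By \eqref{hyp} and \eqref{size},
$$[F_2]\leq\big[(1-H_1(h_1))F\big]\leq[F-\tau_{\zeta_1}F]\leq a,$$
so $[F_j]\leq4^{2-j}a$ for $j\geq2$ by \eqref{quarter}. A fixed
$G\in\cL\cap\B$ satisfies \eqref{hyp} with $A=2[G]$ and $B=0$. We may
therefore apply \eqref{step} to $F_j$ conditionally on
$h_1,\dots,h_{j-1}$, and then take the $L_2$-norm in these variables.
This yields
$$D_j\leq160\,m\,C_d\,2^{-j}a+\sqrt2\,D_{j+1},$$
which also holds for $j=1$ by \eqref{step} itself. On the other hand
$\partial_\xi$ commutes with the $U_i(h_i)$, so \eqref{quarter} gives
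$D_j\leq[\partial_\xi F_j]\leq4^{1-j}[\partial_\xi F]$. Hence
$2^{j/2}D_j\to0$, and
$$D_1\leq160\,m\,C_d\,a\sum_{j\geq1}2^{-\frac{j+1}2}\leq300\,m\,C_d\,a.\qedhere$$
\end{proof}

We will use an embedding at two scales only, in the spirit of
\cite{Ros}. Say that $f$ is \emph{$R$-separating} if $\omega(1)\leq1$
and $\rho(R)\geq3$. If $f$ is a coarse or a uniform embedding of a
nonzero normed space, there are $s,t>0$ with
$0<3\omega(s)\leq\rho(t)<\infty$. Then $x\mapsto f(sx)/\omega(s)$ is
$\frac ts$-separating, and so are its restrictions to subspaces.

\begin{thm}\label{lin}
Assume that there is an $R$-separating map $f:V\to Y$, and let
$\xi\neq0$ be a chaos of order $d$ in $V$. Then there is a random linear
map $T:V\to Y$, taking finitely many values and independent of $\xi$,
such that
$$\bE\|Tx\|\geq\|x\|\quad\text{for all }x\in V,\qquad\text{and}\qquad
\|T\xi\|_{L_2}\leq64\,C_dR\,\|\xi\|_{L_2}.$$
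\end{thm}

\begin{proof}
By homogeneity we may assume $\|\xi\|_{L_2}=\frac18$. Subdividing
segments, we have $\|f(x)-f(y)\|\leq1+\|x-y\|$ for all $x,y$.

We first regularize $f$. Let $\kappa$ be a Borel map from $V$ to a fine
lattice of $V$ with $\|\kappa(x)-x\|\leq\frac1{16}$. Let $w$ be a random
vector with a smooth density and $\|w\|\leq\frac1{16}$. Put
$F_0(y)=\bE f(\kappa(y+w))$. The derivatives of the density have
integral $0$, and the oscillation of $f\circ\kappa$ on unit balls is
bounded. So the first and second derivatives of $F_0$ are bounded, and
$F_0\in\cL$. It satisfies \eqref{hyp} with $A=\frac98$ and $B=1$.

Let $F=P_\eta F_0$ with $\eta$ as in Proposition \ref{smooth}. Using
also \eqref{size},
$$[\partial_\xi F]\leq\frac54C_d,\qquad
\sup_y\|F(y)-f(y)\|\leq1+\frac18+\bE\|\eta\|\leq\frac54 .$$
If $\|x\|=R$, then for every $y$
$$\frac12\leq\|F(y+x)-F(y)\|\leq\int_0^1\|\partial_xF(y+tx)\|\,dt.$$
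By invariance of $\mu$ and homogeneity,
$\mu(\|\partial_xF\|)\geq\|x\|/(2R)$ for all $x\in V$.

By the Hahn--Banach theorem, $\mu$ is a weak$^*$ limit of finitely
supported probability measures, and the convergence is uniform on norm
compact sets of functions. The functions $\|\partial_xF(\cdot)\|$ with
$\|x\|=1$, together with $\bE\|\partial_\xi F(\cdot)\|^2$, form such a
set. So there is a finitely valued random point $y$, independent of
$\xi$, with $\bE\|DF(y)x\|\geq\|x\|/(4R)$ for all $x$ and
$\|DF(y)\xi\|_{L_2}\leq2C_d$. Take $T=4R\,DF(y)$.
\end{proof}

Inequalities comparing two chaoses therefore pass from the target to the
source. For instance, say that $X$ has property $(\alpha)$ if, uniformly
over finite families $(x_{ij})$ in $X$,
$$\Big\|\sum g_ig_j'x_{ij}\Big\|_{L_2}\approx\Big\|\sum g_{ij}x_{ij}\Big\|_{L_2},$$
where $g_i,g_j',g_{ij}$ are independent standard Gaussian variables.
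This is the Gaussian form of the property introduced in \cite{P1}. It
fails in $S_p$ for $p\neq2$: for the matrix units of $\bM_n$, the two
sides are of order $n$ and $n^{\frac12+\frac1p}$.

\begin{cor}\label{lattice}
Assume that a Banach space $X$ embeds coarsely or uniformly into a space
with nontrivial type and property $(\alpha)$, or into a Banach lattice
of finite cotype. Then $X$ has property $(\alpha)$. In particular, $S_p$
has no such embedding if $p\neq2$.
\end{cor}

\begin{proof}
In the first case, let $\xi$ and $\xi'$ be the two sums above, in either
order. Let $T$ be given by Theorem \ref{lin} for $\xi$ and
$V=\mathrm{span}\{x_{ij}\}$, and take it independent of $\xi'$ as well.
If $c$ is the constant of property $(\alpha)$ of the target, then
$$\|\xi'\|_{L_2}\leq\|T\xi'\|_{L_2}\leq c\,\|T\xi\|_{L_2}
\leq64\,c\,C_2R\,\|\xi\|_{L_2}.$$

We reduce the second case to the first one, using standard facts from
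sections 1.a--1.f of \cite{LT}. A lattice $E$ of finite cotype is
$r$-concave for some $r<\infty$ and order continuous, so it can be
viewed as a lattice of measurable functions on a measure space $\Omega$.
Let $Y$ be the lattice on $\Omega\times\bR$ with norm
$$\|\phi\|_Y=\Big\|\int_\bR|\phi(\cdot,t)|^2\,dt\Big\|_E^{1/2}.$$
It is $2$-convex and $2r$-concave, hence it has type $2$. It has
property $(\alpha)$, because both sides are equivalent to
$\|(\sum|x_{ij}|^2)^{1/2}\|_Y$ by the Khintchine--Maurey inequality.
Finally $f(x)(s,t)=1_{\{t\leq x(s)\}}-1_{\{t\leq0\}}$ satisfies
$\|f(x)-f(y)\|_Y=\|x-y\|_E^{1/2}$, so it embeds $E$ into $Y$ coarsely
and uniformly.
\end{proof}

\section{Schatten case}

From now on $1\leq p<\infty$. The complex space $S_p^n$ contains the
real one and is isometric to a subspace of the real $S_p^{2n}$, so we
may work with real matrices. We write $s(x)$ for the diagonal matrix of
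singular values of $x$, in decreasing order.

Given $k$, let $\Gamma_1,\Gamma_2$ be independent $n\times k$ matrices
with independent centered Gaussian entries of variance $\frac1n$. For
$x\in\bM_k$, put
$$\xi(x)=\Gamma_1\,x\,\Gamma_2^{t}.$$
This is a chaos of order $2$ in $S_p^n$, and its law depends only on
$s(x)$. As $\Gamma_i^t\Gamma_i\to1_k$ in $L_2$ when $n\to\infty$, we can
fix $n=n(k)$ so that
\begin{equation}\label{norm}
\frac12\|x\|_p\leq\bE\|\xi(x)\|_p\leq\|\xi(x)\|_{L_2}\leq2\|x\|_p
\qquad\text{for all }x\in\bM_k.
\end{equation}
Expanding the square, we find that for $z\in\bM_n$
\begin{equation}\label{cov}
\bE\big(\mathrm{tr}\,z^t\xi(x)\big)^2=n^{-2}\|z\|_2^2\,\|x\|_2^2.
\end{equation}
For a fixed linear map $T:\bM_n\to Y$, let $\|x\|_T=\bE\|T\xi(x)\|$.
This is a seminorm on $\bM_k$ which depends only on $s(x)$. In
particular it is nondecreasing on positive diagonal matrices. Two
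applications of the Kahane inequality for Gaussian sums give a constant
$c_p$ with
\begin{equation}\label{kah}
\|T\xi(x)\|_{L_{2p}}\leq c_p\|x\|_T.
\end{equation}

\begin{lemma}\label{select}
Assume that $Y$ has nontrivial type and that every $S_p^n$ admits an
$R$-separating map into $Y$. Put $C=512\,C_2R$. For any $k$ and any
nonzero $a,b\in\bM_k$, there is a linear map $T:\bM_{n(k)}\to Y$ with
$$\|a\|_T=\|a\|_p\qquad\text{and}\qquad\|b\|_T\leq C\|b\|_p.$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{lin} to $\xi(b)$. By \eqref{norm}, the random map $T$
satisfies $\bE\|a\|_T\geq\frac12\|a\|_p$ and
$\bE\|b\|_T\leq\frac C4\|b\|_p$. So for one of its values
$\|a\|_T/\|a\|_p>\|b\|_T/(C\|b\|_p)$, and we rescale this value.
\end{proof}

This lemma controls only two sequences of singular values. That will be
enough, because there are copies of $S_p^l$ in which all unit vectors
have nearly the same singular values. To build them we use that
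$(j^{-1/p})$ is an approximate eigenvector for dilations, an idea
familiar from Krivine's theorem \cite{Kri}.

\begin{lemma}\label{copy}
Let $l\geq1$ and $\delta>0$. There are an integer $k_0$, a linear map
$\iota_0:\bM_l\to\bM_{k_0}$ and positive diagonal matrices $a_0,e_0$
such that $\|a_0\|_p=1$, $\|e_0\|_p\leq\delta$ and
$$0\leq a_0-s(\iota_0x)\leq e_0\qquad\text{whenever }\|x\|_p=1.$$
\end{lemma}

\begin{proof}
Let $J\geq2l$, $k_0=lJ$ and
$\iota_0x=x\otimes\mathrm{diag}(j^{-1/p})_{j\leq J}$. Assume
$\|x\|_p=1$, and let $\lambda_1,\dots,\lambda_l$ be the entries of
$s(x)^p$, so that $\sum\lambda_i=1$. The entries
$u_1\geq\dots\geq u_{k_0}$ of $s(\iota_0x)^p$ are the numbers
$\lambda_i/j$. Hence for $t>0$
$$\#\Big\{r\;\Big|\;u_r\geq\frac1t\Big\}=\sum_{i=1}^l\min\{J,\lfloor\lambda_it\rfloor\}.$$
This is at most $t$, and it is at least $t-l$ when $t\leq J$. It follows
that $u_r\leq\frac1r$ for all $r$, and $u_r\geq\frac1{r+l}$ for
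$r\leq J-l$.

Let $a_0$ have entries $r^{-1/p}$. Let $e_0$ have entries
$r^{-1/p}-(r+l)^{-1/p}$ for $r\leq J-l$, and $r^{-1/p}$ for
$J-l<r\leq k_0$. Then $0\leq a_0-s(\iota_0x)\leq e_0$. Moreover
$\|a_0\|_p^p\geq\log J$, whereas
$$\|e_0\|_p^p\leq\sum_{r\geq1}\Big(\frac1r-\frac1{r+l}\Big)+\frac{lJ}{J-l}\leq3l.$$
It remains to take $J$ large and to divide $\iota_0$, $a_0$ and $e_0$ by
$\|a_0\|_p$.
\end{proof}

These two lemmas already embed $S_p^l$ into $L_1(Y)$. To come back to
$Y$ we need a classical variance estimate (see chapter 11 in
\cite{BLM}), whose proof we recall.

\begin{lemma}\label{var}
Let $W_1,\dots,W_L$ be independent symmetric square integrable random
vectors in a finite dimensional normed space. Put $Z=\sum W_i$,
$M=\max\|W_i\|$ and $\sigma^2=\sup_\phi\bE\,\phi(Z)^2$, where $\phi$
runs over the dual unit ball. Then
$$\mathrm{Var}\|Z\|\leq2\sigma^2+8\,\bE\big(M\|Z\|\big).$$
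\end{lemma}

\begin{proof}
Let $Z_i$ be obtained from $Z$ by replacing $W_i$ with an independent
copy $W_i'$. If $\phi$ norms $Z$, then
$(\|Z\|-\|Z_i\|)_+\leq|\phi(W_i-W_i')|$. The Efron--Stein inequality,
followed by symmetrization, gives
\begin{align*}
\mathrm{Var}\|Z\|&\leq\sum_i\bE\big(\|Z\|-\|Z_i\|\big)_+^2
\leq\sigma^2+\bE\sup_\phi\sum_i\phi(W_i)^2\\
&\leq2\sigma^2+2\,\bE\sup_\phi\Big|\sum_i\eps_i\phi(W_i)^2\Big|.
\end{align*}
The function $t^2$ is $2M$-Lipschitz on $[-M,M]$. By the contraction
principle (Theorem 4.12 in \cite{LeT}) for fixed $W_i$, the last
expectation is at most $4\,\bE(M\|\sum\eps_iW_i\|)$. By symmetry this
equals $4\,\bE(M\|Z\|)$.
\end{proof}

\begin{proof}[Proof of the Theorem]
There is $R$ such that every $S_p^n$ admits an $R$-separating map $f$
into $Y$. The points $f(Re_{ii})$, $i\leq n$, are $3$-separated and
within distance $R+1$ of $f(0)$. So $Y$ is infinite dimensional, and the
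case $p=2$ is Dvoretzky's theorem.

Let $p\neq2$. Fix $l\geq1$ and $0<\delta<1$, and take
$k_0,\iota_0,a_0,e_0$ from Lemma \ref{copy}. Choose $L$ such that
$L^{-\frac1{2p}}\leq\delta$ and, if $p<2$, also
$L^{\frac12-\frac1p}\leq\delta$. Put
$$\iota x=L^{-\frac1p}\iota_0x\otimes1_L,\quad
a=L^{-\frac1p}a_0\otimes1_L,\quad e=L^{-\frac1p}e_0\otimes1_L,\quad
a'=L^{-\frac1p}a_0\otimes e_{11}.$$
Adding zeros, we view these matrices in $\bM_k$ for some $k\geq k_0L$.
If $k$ is large enough, there is a positive diagonal $w\in\bM_k$ with
$$\|w\|_2=\|a\|_2\qquad\text{and}\qquad\|w\|_p\leq\delta.$$
Indeed, if $p<2$ then $\|a\|_2\leq L^{\frac12-\frac1p}\leq\delta$ and we
take $w$ of rank one. If $p>2$ we take $w=k^{-1/2}\|a\|_21_k$.

Let $b=e+L^{\frac1{2p}}a'+w$. Then $\|a\|_p=1$ and $\|b\|_p\leq3\delta$,
so Lemma \ref{select} provides $T$ with
$$\|a\|_T=1\qquad\text{and}\qquad\|b\|_T\leq3C\delta.$$
We show that the random linear map $\Lambda x=T\xi(\iota x)$ from
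$S_p^l$ to $Y$ is almost isometric with positive probability.

Fix $x$ with $\|x\|_p=1$. By Lemma \ref{copy} and monotonicity,
$$1-\|b\|_T\leq\|a\|_T-\|e\|_T\leq\|\iota x\|_T=\bE\|\Lambda x\|\leq1.$$
In particular $\|\Lambda x\|_{L_2}\leq c_p$ by \eqref{kah}. We have
$\Lambda x=\sum_{i\leq L}W_i$ with
$W_i=T\xi(L^{-1/p}\iota_0x\otimes e_{ii})$. These vectors are symmetric
and identically distributed. They are independent, as they involve
disjoint sets of columns of $\Gamma_1$ and $\Gamma_2$. We estimate the
two quantities of Lemma \ref{var}. Since
$\|\iota x\|_2\leq\|a\|_2=\|w\|_2$, \eqref{cov} and \eqref{kah} give
$$\sigma\leq\|T\xi(w)\|_{L_2}\leq c_p\|w\|_T\leq c_p\|b\|_T.$$
Since $s(\iota_0x)\leq a_0$, we also have
$$\|M\|_{L_2}\leq\|M\|_{L_{2p}}\leq L^{\frac1{2p}}\|W_1\|_{L_{2p}}
\leq c_pL^{\frac1{2p}}\|a'\|_T\leq c_p\|b\|_T.$$
Altogether
$$\bE\big(\|\Lambda x\|-1\big)^2\leq(1+2c_p^2)\|b\|_T^2+8c_p^2\|b\|_T\leq C'\delta,$$
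where $C'$ depends only on $p$, $R$ and $Y$.

Given a small $\eps>0$, fix a finite $\eps$-net $\mathcal N$ in the unit
sphere of $S_p^l$, and then choose $\delta$ with
$C'\delta\,|\mathcal N|<\eps^2$. By the Chebyshev inequality, some value
of $\Lambda$ satisfies $\big|\|\Lambda x\|-1\big|\leq\eps$ on
$\mathcal N$. The usual net argument gives
$\|\Lambda\|\leq\frac{1+\eps}{1-\eps}$, and then
$\|\Lambda x\|\geq1-\eps-\eps\|\Lambda\|$ on the whole sphere. As $l$
and $\eps$ are arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of the Corollary]
By the Theorem, $\ell_p$ is finitely representable in any space with
nontrivial type into which $S_p$ embeds. This gives i), since uniformly
convex spaces have nontrivial type.

The space $L_q(\M)$ has type $\min\{q,2\}$ and cotype $\max\{q,2\}$
\cite{PX}, so an embedding of $S_p$ forces $p$ to lie between $2$ and
$q$. We have to exclude $2<p<q$. In that case the real space $\ell_p$
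has a linear isometric embedding $u$ into an ultrapower of $L_q(\M)$,
which is some $L_q(\M')$ by \cite{Ray}. Then
$$x+iy\mapsto\big(ux+i\,uy,\ (ux)^*+i\,(uy)^*\big)$$
is a complex linear isomorphic embedding of the complex $\ell_p$ into
$L_q(\M'\oplus\M')$. But for $q>2$, a subspace of a noncommutative
$L_q$-space is either isomorphic to a Hilbert space or contains $\ell_q$
\cite{RX}. Neither holds for $\ell_p$.

Conversely, there are linear isometric embeddings in all the listed
cases. This is clear if $p=q$, and for $p=2$ one takes a row in $S_q$.
For $q<p<2$ we recall Junge's construction \cite{J}. Let $\pi_j$ be the
$j$-th embedding of $\bM_n$ into its infinite tensor power, equipped
with the tracial state, and let $(T_j)$ be the arrival times of a
Poisson process. If $x=x^*$, the $\pi_j(x)$ commute and are independent
and identically distributed. So $\sum_j\eps_jT_j^{-1/p}\pi_j(x)$ is a
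$p$-stable variable, whose $L_q$-norm is $c_{p,q}\,n^{-1/p}\|x\|_p$. A
general $x$ is replaced by
$\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, and one
passes from the spaces $S_p^n$ to $S_p$ by an ultraproduct.
\end{proof}

\section{H\"older case}

The Corollary leaves room for bi-H\"older embeddings when $p=q$ or
$q<p<2$. To rule them out we smooth twice, first at a large scale and
then at a small one.

\begin{lemma}\label{hold}
Let $Y$ have nontrivial type and $0<\alpha\leq1$. Let $f:V\to Y$ satisfy
$\|f(x)-f(y)\|\leq D\|x-y\|^\alpha$, and let $\xi$ be a chaos of order
$2$ in $V$ with $\|\xi\|_{L_2}\leq1$. For every $s>0$, there is an
average $F\in\cL$ of translates of $f$ such that
$$\sup_y\|F(y)-f(y)\|\leq2Ds^\alpha\qquad\text{and}\qquad
[\partial_\xi F]\leq2C_2Ds^{\alpha-1}.$$
\end{lemma}

\begin{proof}
Let $w$ be a random vector with a smooth density and $\|w\|\leq s$. Then
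$P_wf\in\cL$ satisfies \eqref{hyp} with $A=Ds^\alpha$ and
$B=Ds^{\alpha-1}$. Proposition \ref{smooth} for the chaos $s\xi$ gives
the second estimate for $F=P_{s\eta}P_wf$. The first one holds because
$\bE\|w+s\eta\|^\alpha\leq(2s)^\alpha$ by \eqref{size}.
\end{proof}

\begin{thm}\label{snow}
Let $1\leq p<\infty$ with $p\neq2$, $1<q<\infty$ and $0<\alpha<1$. For
any von Neumann algebra $\M$ and any $D$, there is no map
$f:S_p\to L_q(\M)$ such that
$$\|x-y\|_p^\alpha\leq\|f(x)-f(y)\|_q\leq D\|x-y\|_p^\alpha
\qquad\text{for all }x,y\in S_p.$$
\end{thm}

\begin{proof}
Assume that $f$ exists. Let $a,b\in\bM_k$ with
$\|a\|_p=\|b\|_p=\frac12$, and restrict $f$ to $V=S_p^{n(k)}$. Below,
$c$ and the $c_i$ are positive constants independent of $k$, $a$ and
$b$. We will use that $[\tau_xF-F]\leq[\partial_xF]$ for $F\in\cL$.

Put $\xi=\xi(a)$. By \eqref{norm}, $\bE\|\xi\|_p\geq\frac14$ and
$\|\xi\|_{L_2}\leq1$. The Paley--Zygmund inequality shows that
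$\|\xi\|_p\geq\frac18$ with probability at least $\frac1{64}$, hence
$[\tau_\xi f-f]\geq\frac1{64}$. Apply Lemma \ref{hold} with $s$ defined
by $2C_2Ds^{\alpha-1}=\frac1{128}$, and let
$$G=\frac{f-F}{2Ds^\alpha}.$$
This map takes its values in the unit ball of $L_q(\M)$. It is
$\alpha$-H\"older with constant $s^{-\alpha}$, and
$[\tau_\xi G-G]\geq c_1$.

Let $\Phi=M_{q,2}\circ G:V\to L_2(\M)$. By \cite{Ric}, $M_{q,2}$ and its
inverse $M_{2,q}$ are H\"older on the unit balls. So $\Phi$ is H\"older,
with an exponent and a constant independent of $k$, $a$ and $b$, and the
Jensen inequality gives
$$c_1\leq[\tau_\xi G-G]\leq c\,[\tau_\xi\Phi-\Phi]^{\min\{\frac2q,1\}}.$$
Thus $[\tau_\xi\Phi-\Phi]\geq c_2$. Now apply Lemma \ref{hold} to $\Phi$
and the chaos $\xi(b)$, with a small value of the scale. We get
$\Psi:V\to L_2(\M)$ with $\sup_y\|\Psi(y)-\Phi(y)\|_2\leq c_2/4$ and
$[\partial_{\xi(b)}\Psi]\leq c_3$. Then
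$$[\partial_{\xi(a)}\Psi]\geq[\tau_\xi\Psi-\Psi]\geq\frac{c_2}2.$$
As $\Psi$ takes its values in a Hilbert space, \eqref{cov} shows that
$[\partial_{\xi(x)}\Psi]$ is proportional to $\|x\|_2$. Therefore
$\|b\|_2\leq\frac{2c_3}{c_2}\|a\|_2$. Taking for $a$ and $b$ a rank one
matrix and a multiple of $1_k$, in the appropriate order, we get
$k^{|\frac1p-\frac12|}\leq\frac{2c_3}{c_2}$ for all $k$. This is a
contradiction.
\end{proof}

\begin{rk}{\rm
Applied to the action of $S_p$ on itself by translations, Theorem
\ref{snow} shows that Theorem 1 of \cite{MdS} has no noncommutative
analogue. Our arguments do not decide whether Theorem \ref{snow} holds
for $q=1$. Being local, they also do not decide whether $S_p$ embeds
coarsely into $S_q$ itself when $q<p<2$.}
\end{rk}

\end{document}
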